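\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Single-file diffusion driven by fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study infinitely many impenetrable particles on the line, each driven by its own fractional Brownian motion of Hurst index $H$, and find the growth exponent of the variance of a tagged particle for every $H$. For $H<1/4$ the variance stays bounded, and the system is a one-dimensional crystal. For $1/4\le H<3/4$ the particles follow a harmonic chain driven by the same noise, so the fluctuations are Gaussian with variance of order $t^{2H-1/2}$ ($\log t$ at $H=1/4$). For $H>3/4$ the harmonic approximation fails: the variance is of order $t^{4H/3}$ and the system phase separates.
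\end{abstract}

\section{Introduction}

Place a particle at each point of the lattice $u\zz$, $u>0$, and let the particles move according to
\begin{equation}\label{eq:sys}
X_i(t)=ui+W_i(t)+L_{i-1}(t)-L_i(t),\qquad i\in\zz .
\end{equation}
Here the $W_i$ are independent fractional Brownian motions with $\E W_i(t)^2=t^{2H}$, $0<H<1$. The gaps $Z_i=X_{i+1}-X_i$ must stay nonnegative. Each $L_i$ is continuous and nondecreasing, starts from $0$, and increases only when $Z_i=0$. We also require $L_i(t)=O(|i|)$ as $|i|\to\infty$ for each $t$, which makes the solution unique (see Section \ref{sec:proc}). The displacements are denoted by $Y_i=X_i-ui$.

\smallskip

In physical terms, each particle is overdamped and feels its own random force. Two particles in contact push each other with equal and opposite forces, and $L_i(t)$ is the total impulse transmitted across the $i$-th gap.

\smallskip

For $H=1/2$ the $X_i$ are ranked independent Brownian motions. This is the model of Harris \cite{H}, who found that the variance of a tagged particle grows like $t^{1/2}$; see \cite{A}, \cite{PS} for the exclusion process. The argument rests on the fact that a collision can be replaced by an exchange of labels. If one \emph{defines} collisions in this way, then general driving processes can be treated \cite{DGL}, and for fractional Brownian motions one arrives at the variance $t^H$ given by the rule of Percus \cite{Pe}, \cite{BS}. However, exchanging labels also exchanges the memories of the two noises. In \eqref{eq:sys} each particle keeps its noise, as in models of active matter \cite{Do}. For $H\ne1/2$ there is then no known reduction to independent particles, no Markov property and no explicit stationary law.

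\smallskip

The usual approach in physics is to replace the hard cores by linear springs \cite{Li}. This leads to the \emph{harmonic chain}
\begin{equation}\label{eq:chain}
d\hat Y_i=D\,(\hat Y_{i+1}-2\hat Y_i+\hat Y_{i-1})\,dt+dW_i,\qquad \hat Y_i(0)=0.
\end{equation}
Ikeda \cite{I} solved this chain (his parameter $\theta$ is $H-1/2$). He found that the mean square displacement grows like $t^{2H-1/2}$ for all $H>1/4$, and that it stays bounded for $H<1/4$. The latter means crystalline order, which short-range forces cannot produce in one dimension at thermal equilibrium. A related effect in two dimensions was observed numerically in \cite{GCB}. To our knowledge, it was not known for any $H\neq1/2$ whether hard-core particles obey these predictions. We prove that they do when $H<3/4$ and that they do not when $H>3/4$.

\smallskip

The spring constant is determined as follows. For $H<3/4$ we show in Proposition \ref{prop:pressure} that the \emph{pressure}
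$$
\Pi(u)=\lim_{t\to\infty}\E L_0(t)/t
$$
exists and lies in $(0,\infty)$. Self-similarity gives $\Pi(u)=\Pi(1)u^{1-1/H}$, and we take $D=-\Pi'(u)>0$ in \eqref{eq:chain}.

\begin{theorem}\label{thm:tag}
Let $u>0$.
\begin{enumerate}[1.]
\item If $H<1/4$, then $\sup_{t\ge0}\E|X_0(t)|^q<\infty$ for every $q\ge1$.
\item If $1/4\le H<3/4$, then
$$
\E\big(X_0(t)-\hat Y_0(t)\big)^2=o\big(\E \hat Y_0(t)^2\big),\qquad t\to\infty .
$$
In particular, $X_0(t)$ is asymptotically normal, and
$$
\E X_0(t)^2\sim\frac{\log t}{8\sqrt{\pi D}}\quad(H=1/4),\qquad
\E X_0(t)^2\sim\frac{c_H}{\sqrt D}\,t^{2H-1/2}\quad(H>1/4),
$$
where $c_H=\frac1{2\pi}\int_\rr\E\big(\int_0^1e^{-y^2r}dW_0(r)\big)^2dy$.
\item If $H>3/4$, then $\E X_0(t)^2/t^{4H/3}$ is bounded away from $0$ and $\infty$ as $t\to\infty$. If $H=3/4$, then $\E X_0(t)^2=t^{1+o(1)}$.
\end{enumerate}
\end{theorem}

The change of exponent at $H=3/4$ comes with a phase transition. Note that $\E Z_0(t)=u$, so the laws of the sequences $Z(t)=(Z_i(t))_{i\in\zz}$ are tight.

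\begin{theorem}\label{thm:gap}
Let $u>0$.
\begin{enumerate}[1.]
\item If $H<3/4$, then every limit point in law $Z$ of $Z(t)$ as $t\to\infty$ satisfies $(Z_1+\dots+Z_k)/k\to u$ almost surely.
\item If $H>3/4$, then $Z_0(t)\to0$ in probability as $t\to\infty$.
\end{enumerate}
\end{theorem}

Thus, for $H>3/4$ the particles jam at every density, and the free volume collects in a vanishing fraction of the gaps.

\begin{rmk}
The points $X_i+ai$ describe hard rods of length $a$. For $H<1/4$, scaling gives $\E Y_i(t)^2\le Cu^2$. Hence the crystalline order parameter of \cite{I} satisfies $\E\cos\frac{2\pi(X_i(t)+ai)}{a+u}\ge1-\frac{2\pi^2Cu^2}{(a+u)^2}$ at all times. This is positive at high enough packing fractions.
\end{rmk}

\begin{rmk}
By translation invariance, part 2 of Theorem \ref{thm:tag} applies to every particle. So for $1/4<H<3/4$ the fields $n^{1/4-H}Y_{\lfloor x\sqrt n\rfloor}(nt)$ have the same finite-dimensional limits as those of the chain. The limit solves the heat equation with additive noise that is white in space and fractional in time.
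\end{rmk}

Here is an outline of the proof. We construct the system path by path, by iterating one-dimensional Skorokhod maps. This technique places no condition on the law of the noise; it is used in \cite{HR} for the orthant and in \cite{GS} for interlacing particles. Unfolding the iteration expresses $L_i(t)$ as the value of a control problem for a random walk on the gaps, a time-dependent relative of the obstacle problem for divisible sandpiles \cite{LP}. In particular, $L_i(t)$ is convex in $(u,W)$. Its derivative in $u$ counts the steps of the optimal walk, and convexity shows that this walk is diffusive on all scales above the size of the displacements. Its derivative in $W$ is given by the law of the same walk, so diffusivity in turn bounds the displacements. This loop improves a bound $M$ to roughly $M^{H+1/4}$, and it closes exactly when $H<3/4$.

\smallskip

The optimal walk plays the part of the Helffer--Sj\"ostrand walk for gradient fields \cite{NS}, \cite{GOS}; for a representation of this kind with reflection, see \cite{DZ}. The use of a random minimal scale is borrowed from quantitative homogenization \cite{AS}. At the formal value $H=1$, the length $t^{2H/3}$ becomes the one known from ballistic aggregation \cite{CPY}.

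\smallskip

Three questions are not settled here: the value of $\Pi(1)$ for $H\ne1/2$, the limit law of the tagged particle for $H>3/4$, and the behavior at $H=3/4$ beyond the exponent, including whether the system phase separates there.

\smallskip

Section \ref{sec:proc} constructs the process. Section \ref{sec:pressure} treats the pressure, Section \ref{sec:walks} the optimal walks, and Section \ref{sec:limit} contains the proofs of the two theorems.

\section{Processes with contact interaction}\label{sec:proc}

We write $\|\cdot\|_q$ for the norm in $L^q(\PP)$ and $|\cdot|$ for the norm in $\ell^2(\zz)$. Constants $c,C$ may depend on $H$ and on fixed auxiliary parameters, but never on times, sites or block lengths. For a sequence $y$, let $y_i^*$ be the supremum of the averages of $|y_j|$ over finite intervals containing $i$ or $i+1$. If $y$ is stationary, the maximal ergodic theorem gives $\|y_i^*\|_q\le C_q\|y_0\|_q$ for $q>1$.

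\subsection{The Skorokhod map as a control problem}

Let $w=(w_j)_{j\in\zz}$ be continuous paths starting from $0$. Call $w$ \emph{admissible} if, for each $t$, the $\frac H2$-H\"older seminorms $A_j$ of $w_j$ on $[0,t]$ satisfy $A_j^*=O((1+|j|)^\epsilon)$ for all $\epsilon>0$. Admissible families form a vector space. For $w=W$ we have $\|A_j^*\|_q\le C_qt^{H/2}$ for all $q$, so $W$ is almost surely admissible.

A \emph{strategy from $(i,t)$} consists of a simple random walk $S$ with $S_0=i$, an integrable stopping time $N$, and times $t\ge\tau_0\ge\dots\ge\tau_{N-1}>0$, where $\tau_n$ is a function of $S_0,\dots,S_n$. We say that the step from $S_n$ to $S_{n+1}$ is made at time $\tau_n$. The symbols $\bP,\bE$ refer to the walk only. Set
$$
\nu=\tfrac12\bE N,\qquad g_j=\tfrac12\bE\,\#\{n<N:S_n=j\},\qquad
G(w)=\tfrac12\bE\sum_{n<N}(w_{S_n}-w_{S_n+1})(\tau_n).
$$
Optional stopping applied to $\one_{\{S_n\ge j\}}$ gives
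\begin{equation}\label{eq:g}
g_j-g_{j-1}=\one_{\{j\le i\}}-\bP(S_N\ge j).
\end{equation}
So $g$ is unimodal with mode $i$ and total mass $\nu$. Consequently,
\begin{equation}\label{eq:avg}
g/\nu\ \text{ is a mixture of uniform laws on intervals containing } i .
\end{equation}
If $y_j=O(|j|)$, then summation by parts and $\bE(S_N-i)^2=2\nu$ give
\begin{equation}\label{eq:grad}
\Big|\sum_jg_j(y_{j+1}-y_j)\Big|\le\bE\sum_{i\wedge S_N<j\le i\vee S_N}|y_j|\le y_i^*\sqrt{2\nu}.
\end{equation}

Given a solution of \eqref{eq:sys}, define the \emph{contact walk from $(i,t)$} as follows. Put $\tau_{-1}=t$, let $\tau_n$ be the last zero of $Z_{S_n}$ in $[0,\tau_{n-1}]$, and let $N$ be the first $n$ for which there is no such zero. In words, the walk runs backward in time and steps whenever the gap it occupies is closed.

\begin{proposition}\label{prop:map}
For admissible $w$ and $u>0$, the system \eqref{eq:sys} driven by $w$ has a unique solution. It satisfies
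\begin{equation}\label{eq:var}
L_i(t)=\sup\big(G(w)-u\nu\big)\le B_i:=C_u\,t^2(A_i^*)^{4/H},
\end{equation}
where the supremum is over strategies from $(i,t)$ and is attained by the contact walk. The gaps $Z_i(t)$ are nondecreasing in $u$. Moreover, let $s\ge0$ and $\tilde w=w(s+\cdot)-w(s)$. Every strategy from $(i,T)$ satisfies
\begin{equation}\label{eq:restart}
L_i(s+T)-L_i(s)\ge G(\tilde w)-\sum_jg_jZ_j(s).
\end{equation}
Equality holds for the steps made at times greater than $s$ by the contact walk from $(i,s+T)$, with their times shifted by $s$.
\end{proposition}

\begin{proof}
We may assume $A_i^*>0$. Choose $h$ with $A_i^*h^{H/2}=u/4$, and let $w^h(s)=w(h\lfloor s/h\rfloor)$. By \eqref{eq:avg}, $|G(w-w^h)|\le u\nu/2$. The path $w^h$ has at most $t/h$ jumps. Apply \eqref{eq:grad} to each jump, stopping the strategy when its next step would be made before that jump. This gives
$$
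|G(w^h)|\le\frac u4\,\frac th\sqrt{2\nu}\le\frac{u\nu}4+\frac u8\Big(\frac th\Big)^2 .
$$
Hence every strategy from $(i,t)$ satisfies
\begin{equation}\label{eq:apriori}
G(w)-u\nu\le B_i-u\nu/4 .
\end{equation}

Define $L$ by the supremum in \eqref{eq:var}, and let $L^{(n)}$ be the supremum over strategies with $N\le n$. Conditioning on the first step, we find
$$
2L_i^{(n+1)}(t)=\sup_{s\le t}\big(-x_i^{(n)}(s)\big)_+,\qquad x_i^{(n)}=u+w_{i+1}-w_i-L_{i-1}^{(n)}-L_{i+1}^{(n)} .
$$
That is, $2L_i^{(n+1)}$ is the regulator of $x_i^{(n)}$ in the Skorokhod problem on $[0,\infty)$. By \eqref{eq:apriori}, only strategies with $\nu\le4B_i/u$ matter. Stopping such a strategy after $n$ steps loses at most $\bE[B_{S_n};N>n]$, which is $O(n^{-1/2})$ by the Cauchy--Schwarz inequality. So $L_i^{(n)}\to L_i$ uniformly on $[0,t]$, and $L$ is a solution.

Adding a nonnegative nondecreasing function to a path increases the reflected path, and it subtracts a nonnegative nondecreasing function from the regulator \cite{KW}. By induction on $n$, this is what happens to each $x_i^{(n)}$ when $u$ increases. The monotonicity of $Z_i=\lim_n(x_i^{(n)}+2L_i^{(n+1)})$ follows.

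Now take any solution and put $\ell=L(s+\cdot)-L(s)$. Since $\ell_j$ is nondecreasing and $Z_j\ge0$, for $\tau\le\tau'$ we have
$$
\ell_j(\tau')\ge\ell_j(\tau)\ge\tfrac12\big(\ell_{j-1}+\ell_{j+1}+\tilde w_j-\tilde w_{j+1}\big)(\tau)-\tfrac12Z_j(s).
$$
Iterating $n$ times along a strategy and letting $n\to\infty$ gives \eqref{eq:restart}. Along the contact walk both inequalities are equalities, and $\ell$ vanishes where the walk ends. So for this walk stopped after $n$ steps, the two sides of \eqref{eq:restart} differ by at most $\bE[\ell_{S_n}(T);N>n]$. For $s=0$, writing $\nu_n=\frac12\bE(N\wedge n)$, we get from \eqref{eq:apriori} that
$$
0\le B_i-u\nu_n/4+O(1+\sqrt{\nu_n}).
$$
Thus $\bE N<\infty$. The difference then tends to $0$ by Cauchy--Schwarz, for every $s$. The case $s=0$ shows that any solution is given by \eqref{eq:var}.
\end{proof}

From now on $w=W$. We show the initial gap as a superscript, and $u=1$ when there is none. This is no loss of generality, because
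\begin{equation}\label{eq:scale}
(X^u,L^u)(t)\ \overset{d}{=}\ u\,(X,L)(u^{-1/H}t)\quad\text{as processes.}
\end{equation}
By \eqref{eq:var}, $\|L_0(t)\|_q\le C_qt^4$ for all $q$.

\subsection{A Gaussian inequality}

For a contact walk from $(i,t)$, let $N(r)$ be the number of steps made at times greater than $t-r$, and let $S(r)=S_{N(r)}$. The \emph{kernel} of $L_i(t)$ is the random function
$$
f_j(r)=\one_{\{j\le i\}}-\bP(S(r)\ge j),\qquad j\in\zz,\quad0\le r\le t .
$$
By \eqref{eq:g}, this walk has $G(w)=\sum_j\int_0^tf_j(t-s)\,dw_j(s)$, where the integrals are defined by parts. For deterministic $f$, the kernel of the Wiener integral $\sum_j\int_0^tf_j(t-s)\,dW_j(s)$ is $f$ itself. We extend the definition linearly, and set all kernels to zero for $r>t$. For an interval $I$, put
$$
\cN(f;I)=\int_I\Big(|f(r)|^2r^{2H-1}+\one_{\{H<1/2\}}\int_0^r|f(r+h)-f(r)|^2h^{2H-2}dh\Big)dr .
$$

\begin{proposition}\label{prop:gauss}
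Let $F$ be a linear combination of finitely many $L_i(t)$ and a Wiener integral, with kernel $f$. Let $\sigma^2=\cN(f;[0,t])$, and let $\xi$ be an independent standard Gaussian variable. Then $\E\Phi(F-\E F)\le\E\Phi(C\sigma\xi)$ for every even convex $\Phi$, with $C$ depending only on $H$.
\end{proposition}

\begin{proof}
For a deterministic scalar function $\phi$ supported in $[0,t]$, the variance of $\int\phi(t-s)\,dW_0(s)$ is a constant multiple of
$$
\iint\frac{\phi(r)\phi(r')}{|r-r'|^{2-2H}}\,dr\,dr',\qquad\int\phi^2,\qquad\text{or}\qquad\iint_{\rr^2}\frac{(\phi(r)-\phi(r'))^2}{|r-r'|^{2-2H}}\,dr\,dr',
$$
according as $H>1/2$, $H=1/2$ or $H<1/2$; see \cite{PT}. The first is at most $C\int\phi(r)^2r^{2H-1}dr$ by Schur's test, since $\int_0^\infty|1-x|^{2H-2}x^{-H}dx<\infty$. In the third, the pairs $r<r'$ with $r'>2r$ contribute at most $C\int\phi(r)^2r^{2H-1}dr$. So a Wiener integral with kernel $f$ has variance at most $C\cN(f;[0,t])$.

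We now use the rotation argument of Maurey and Pisier \cite{Pi}. Let $W'$ be an independent copy of $W$, and set $W_\theta=W\cos\theta+W'\sin\theta$ and $W_\theta'=\partial_\theta W_\theta$. By \eqref{eq:var}, $L_i(t)$ is a finite convex function on the span of $W$ and $W'$. Hence its value at $W_\theta$ is Lipschitz in $\theta$. The contact walk for $W_\theta$ provides an affine minorant that is exact at $W_\theta$. So the derivative in $\theta$, where it exists, is $G(W'_\theta)$ for that walk. Since $W'_\theta$ is an independent copy of $W_\theta$, we conclude that $F(W')-F(W)=\int_0^{\pi/2}\Delta_\theta\,d\theta$, where $\Delta_\theta$ given $W_\theta$ is centered Gaussian with variance at most $C\sigma^2(W_\theta)$. Apply Jensen's inequality in $W'$ and in $\theta$.
\end{proof}

Call $f$ \emph{$\beta$-regular} on an interval if $|f|^2\le\beta$ there and
$$
|f(r')-f(r)|^2\le e(r')-e(r),\qquad r<r',
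$$
for a nondecreasing $e$ whose total increment is at most $\beta$. Extending $f$ by zero beyond $t$ at most doubles $\beta$. Since $\int(e(r+h)-e(r))\,dr\le\beta h$, we have
\begin{equation}\label{eq:reg}
\cN(f;[T,2T])\le C\beta T^{2H},\qquad\cN(f;[0,T])\le C\beta T^{2H}
\end{equation}
when $f$ is $\beta$-regular on $[T,4T]$ and on $[0,2T]$, respectively. In the first bound, the increments with $h\le\delta T$ contribute at most $C\beta(\delta T)^{2H}$.

\begin{proposition}\label{prop:mart}
For an integer-valued martingale $M$ there is a nondecreasing function $e$ such that, for $r<r'$,
$$
\sum_j\big(\bP(M(r')\ge j)-\bP(M(r)\ge j)\big)^2\le e(r')-e(r)\le\bE|M(r')-M(r)| .
$$
\end{proposition}

\begin{proof}
Take an independent copy $M'$ and set $e(r)=\frac12\bE|M(r)-M'(r)|$. The sum equals $\bE|M(r)-M'(r')|-e(r)-e(r')$, and $\bE|M(r)-M'(r')|\le2e(r')$ by Jensen's inequality. The second bound is the triangle inequality.
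\end{proof}

Write $\nu_i(s,T)$ for $\frac12\bE N(T)$ of the contact walk from $(i,s+T)$. The kernel $f$ of $L_0(t)$ has $|f(r)|^2\le\bE|S(r)|$. So it is $\sqrt{2\nu_0(0,t)}$-regular on $[0,t]$, and Proposition \ref{prop:gauss} gives
\begin{equation}\label{eq:Lfluct}
\|L_0(t)-\E L_0(t)\|_q\le C_q\,t^H\,\|\nu_0(0,t)^{1/4}\|_q .
\end{equation}

\section{The pressure}\label{sec:pressure}

Fix $s\ge0$, and let $\tilde L^v$ be the solution with initial gap $v$ driven by $\tilde W=W(s+\cdot)-W(s)$. It has the law of $L^v$. It is not independent of the past, and we never need it to be. Let $\nu=\nu_i(s,T)$, and let $\tilde\nu$ be half the expected number of steps of the contact walk of $\tilde L^1$ from $(i,T)$. Use these two walks in \eqref{eq:restart}, and apply \eqref{eq:grad} to $Z_j(s)-1=Y_{j+1}(s)-Y_j(s)$. For every $v>0$ we obtain
\begin{equation}\label{eq:comp}
\tilde L^1_i(T)-Y_i^*(s)\sqrt{2\tilde\nu}\le L_i(s+T)-L_i(s)\le\tilde L_i^v(T)+(v-1)\nu+Y_i^*(s)\sqrt{2\nu}.
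\end{equation}
The case $s=0$, $v=1/2$ gives
\begin{equation}\label{eq:nu}
\nu_0(0,t)\le2L_0^{1/2}(t)\ \overset d=\ L_0(2^{1/H}t).
\end{equation}

We also use the block averages
\begin{equation}\label{eq:block}
\bar Y_k=\frac1k\sum_{j=1}^kY_j=\frac1k\Big(\sum_{j=1}^kW_j+L_0-L_k\Big).
\end{equation}
The ordering of the particles implies $Y_0-k\le\bar Y_k\le Y_{k+1}+k$. The $Y_j$ are centered and identically distributed, so
\begin{equation}\label{eq:order}
\PP(|Y_0|>x+k)\le\PP(|\bar Y_k|>x),\qquad\E|\bar Y_k-Y_0|\le2k .
\end{equation}

\begin{proposition}\label{prop:pressure}
Let $m(t)=\E L_0(t)$ and $\gamma_0=\max(1,4H/3)$. Then $m(t)=O(t^\gamma)$ for all $\gamma>\gamma_0$. If $H>3/4$, this holds for $\gamma=\gamma_0$ as well. If $H<3/4$, then $m(t)/t$ converges to a limit $\Pi(1)\in(0,\infty)$.
\end{proposition}

\begin{proof}
Suppose that $m(t)\le Kt^\gamma$ for all $t\ge1$, where $K\ge1$ and $\gamma_0\le\gamma\le4$. We know this for $\gamma=4$ and some $K$. The constants below do not depend on $K$ or $\gamma$. Let $t\ge1$ and $s\le t$. By \eqref{eq:nu} and \eqref{eq:Lfluct},
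\begin{equation}\label{eq:crudeL}
\E\nu_0(0,s)\le CKt^\gamma,\qquad\|L_0(s)-m(s)\|_2\le CK^{1/4}t^{H+\gamma/4}.
\end{equation}
Take $k=\lceil K^{1/8}t^{H/2+\gamma/8}\rceil\ge t^{2H/3}$ in \eqref{eq:block} and \eqref{eq:order}. Then
\begin{equation}\label{eq:crudeY}
\|Y_0(s)\|_2\le k+t^Hk^{-1/2}+CK^{1/4}t^{H+\gamma/4}k^{-1}\le CK^{1/8}t^{H/2+\gamma/8}.
\end{equation}
Now take expectations in \eqref{eq:comp} with $v=1$, noting that $\nu\le\nu_i(0,s+T)$. For $s+T\le t$ we get
\begin{equation}\label{eq:add}
|m(s+T)-m(s)-m(T)|\le CK^{5/8}t^{\gamma'},\qquad\gamma'=\frac H2+\frac{5\gamma}8 .
\end{equation}
Applied with $s=T$ along powers of $2$, this shows that $m(t)=O(t^{\gamma''})$ for each $\gamma''>\max(1,\gamma')$. The map $\gamma\mapsto\gamma'$ is a contraction with fixed point $4H/3$, so the first claim follows by iteration.

Let $H>3/4$ and $\gamma_0<\gamma\le4$, and take the least possible $K$. Then \eqref{eq:add} gives $K\le1+m(2)+2^{1-\gamma_0}K+CK^{5/8}$. So $K$ stays bounded as $\gamma\downarrow\gamma_0$.

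Let $H<3/4$. Then $\gamma'<1$ for $\gamma$ close to $1$. A sequence that is additive up to an error $O(t^{\gamma'})$, $\gamma'<1$, has a finite asymptotic slope \cite{BE}. As $m$ is monotone, $m(t)/t$ converges. Finally, $Z_0(s+T)\ge0$ implies
$$
2\big(L_0(s+T)-L_0(s)\big)\ge\big(\tilde W_0(T)-\tilde W_1(T)\big)_+-Z_0(s).
$$
The right side has mean $cT^H-1$, which is positive for large $T$. So the limit is positive.
\end{proof}

Until the end of Section \ref{sec:walks} we assume $H<3/4$, and we write
$$
\kappa=H+\tfrac14<1,\qquad M_q(t)=1+\sup_{s\le t}\|Y_0(s)\|_q<\infty .
$$
The next statement identifies the rate at which the contact walk steps.

\begin{proposition}\label{prop:clock}
For $\eta>0$ and $q\ge1$ there is $C$ such that, for all $i,s,T$,
$$
\big\|\big(|\nu_i(s,T)-DT|-\eta T\big)_+\big\|_q\le CM_{2q}(s)^2 .
$$
\end{proposition}

\begin{proof}
Suppose that $\|\nu_0(0,t)\|_q\le C(1+t)$; this is true for $q=1$. Then \eqref{eq:Lfluct} gives $\|L_0(t)-m(t)\|_{4q}\le C(1+t)^\kappa$, and \eqref{eq:nu} gives $\|\nu_0(0,t)\|_{4q}\le C(1+t)$. So both bounds hold for all moments. Since $\kappa<1$, for fixed $v,\delta>0$ every moment of
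$$
R_v=\big(|\tilde L_i^v(T)-\Pi(v)T|-\delta^2T\big)_+
$$
is bounded uniformly in $T$.

Let $\delta<1/2$ and take $v=1\pm\delta$ in \eqref{eq:comp}. We have $\Pi(1\pm\delta)=\Pi(1)\mp\delta D+O(\delta^2)$ and $y\sqrt{2\nu}\le\delta^2\nu+y^2/\delta^2$. Also $\tilde\nu\le CT+2R_{1/2}$ by \eqref{eq:nu}. Therefore
$$
\delta|\nu-DT|\le\delta^2\nu+C\delta^2T+2\delta^{-2}Y_i^*(s)^2+R_{1-\delta}+R_1+R_{1+\delta}+R_{1/2},
$$
with $C$ independent of $\delta$. Bound $\nu$ on the right by $|\nu-DT|+DT$, and choose $\delta$ small in terms of $\eta$.
\end{proof}

\section{Contact walks}\label{sec:walks}

Fix $t\ge1$ and an integer $k\ge1$. By a \emph{scale} we mean a number $T=2^{-l}t\ge1$, $l=0,1,\dots$. Let $d(i)$ be the distance from $i$ to $\{0,k\}$.

\subsection{A single walk}

\begin{proposition}\label{prop:good}
For each $\eta\in(0,1)$ there is a random variable $\cT=\cT(t,k,\eta)\ge1$ with
\begin{equation}\label{eq:Tmom}
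\|\cT\|_{q-3}\le C_{q,\eta}\,M_{2q}(t)^{2q/(q-2)},\qquad q\ge4,
\end{equation}
such that the following hold for every scale $T$.
\begin{enumerate}[1.]
\item The contact walks from $(0,t)$ and $(k,t)$ have $\bE N(T)\le C(T+\cT)$.
\item If $\cT\le T\le t/2$, then for every $i$ the contact walk from $(i,t-T)$ has $\bE N(T)\le CT(1+d(i)/T^2)$.
\item If in addition $d(i)\le T^2$, then this walk satisfies
$$
\bP\Big(\sup_{r\le T}|N(r)-2Dr|>\eta T\Big)\le\eta .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n$ be a large integer depending on $\eta$, and put $\epsilon=n^{-2}$. To a scale $T$ attach the interval $[t-T,t]$. If $T\le t/2$, attach also $[t-2T,t-T]$ and its $n$ equal parts. Define
$$
R_T=\sup\frac{\big(|\nu_i(s,T')-DT'|-\epsilon T\big)_+}{1+d(i)/T^2},\qquad
\cT=n^2+\epsilon^{-1}\max_TR_T\one_{\{R_T>\epsilon T\}},
$$
where the supremum is over $i\in\zz$ and the attached intervals $[s,s+T']$. Then $R_T\le\epsilon(T+\cT)$ always, and $R_T\le\epsilon T$ if $T\ge\cT$. This gives claims 1 and 2.

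Let $\Theta=M_{2q}(t)^{2q/(q-2)}$. Summing Proposition \ref{prop:clock} over $i$, we get $\E R_T^q\le CT^2\Theta^{q-2}$. Hence $\E[R_T^{q-3};R_T>\epsilon T]$ is at most $C\Theta^{q-3}(T/\Theta)^{2(q-3)/q}$ by H\"older's inequality, and at most $C\Theta^{q-3}(\Theta/T)$ by Markov's. Sum the first bound over $T\le\Theta$ and the second over $T>\Theta$ to obtain \eqref{eq:Tmom}.

For claim 3, let $N_l$ be the number of steps made in the $l$-th of the $n$ parts, counted backward in time. A walk that starts at the upper end of a part, from a site with $d\le3T^2$, makes there $2DT/n+O(\epsilon T)$ steps on average. This is at most $\mu=3DT/n$ if $n$ is large. For a given path $S$, the step times are nondecreasing functions of the starting time. So the bound $\mu$ also holds for a walk that starts inside the part.

Condition on the steps in the first $l-1$ parts, and suppose there are at most $T^2$ of them. The Markov property gives
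$$
\bE(N_l-x)_+\le\mu\,\bP(N_l\ge x)\qquad\text{for integers }0\le x\le T^2 .
$$
So $N_l'=N_l\wedge\lfloor T^2\rfloor$ satisfies $\bE(N_l-N_l')\le\mu^2/\lfloor T^2\rfloor\le C$. Summing over $x$ gives $\bE(N_l')^2\le2\mu(\mu+1)$. As $T\ge n^2$, the variable $N_l'$ has conditional mean $2DT/n+O(T/n^2)$ and conditional variance $O(T^2/n^2)$. By claim 2, $\bP(N(T)>T^2)\le C/T$. Doob's inequality and the monotonicity of $N(\cdot)$ now bound the probability in claim 3 by $C/(n\eta^2)+C/n^2$, which is at most $\eta$ for large $n$.
\end{proof}

\subsection{A pair of walks}

Let $S^0$ and $S^k$ be independent contact walks from $(0,t)$ and $(k,t)$. By \eqref{eq:block}, the kernel of $\bar Y_k(t)$ is
$$
p_j(r)=\frac1k\Big(\bP(S^k(r)\ge j)-\bP(S^0(r)\ge j)\Big).
$$
Perform the steps of the two walks one by one in order of decreasing time, giving priority to $S^0$ in case of a tie. Freeze both walks as soon as they occupy the same site. Let $U(r)\le V(r)$ be their positions after all steps at times greater than $t-r$. These are martingales, and, step by step, $V-U$ is a simple random walk absorbed at $0$. If the walks meet at site $x$ at time $\tau$, then without freezing each would continue as a contact walk from $(x,\tau)$. Their contributions to $p$ cancel, so
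\begin{equation}\label{eq:p}
p_j(r)=\frac1k\,\bP\big(U(r)<j\le V(r)\big),\qquad\sum_jp_j(r)=1 .
\end{equation}
Let $\rho(r)=\bP(U(r)<V(r))$, and let $J(r)$ be the expected number of steps of the frozen pair at times greater than $t-r$. For $T\ge1$ set
$$
b(T)^2=1+\int_1^Tr^{2H-3/2}\,dr .
$$

\begin{proposition}\label{prop:pair}
Let $\cT=\cT(t,k,\eta_0)$ with $\eta_0=\min(D,1/8)$. For every scale $T$,
\begin{equation}\label{eq:rhoJ}
\rho(T)\le C\zeta,\qquad J(T)\le CT\zeta,\qquad\text{where }\ \zeta=\frac k{\sqrt T}+\frac\cT T .
\end{equation}
The kernel $p$ is $\beta_T$-regular on $[T,4T]$ with
\begin{equation}\label{eq:beta}
\beta_T=\frac C{\sqrt T}\Big(1+\frac{\cT}{k\sqrt T}\Big)^2,
\end{equation}
and
\begin{equation}\label{eq:Np}
\cN(p;[0,T])\le C\big(b(T)^2+\cT^{2\kappa}/k^2\big).
\end{equation}
\end{proposition}

\begin{proof}
For $T<2\cT$, \eqref{eq:rhoJ} follows from claim 1 of Proposition \ref{prop:good}. Let $\cT\le T\le t/2$. The same claim gives $\bE[d(U(T))^2+d(V(T))^2]\le CT$, so
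\begin{equation}\label{eq:range}
\bP\big(d(U(T))\vee d(V(T))>T^2\big)\le CT^{-3}.
\end{equation}
Also $\bP(V(T)-U(T)>\delta\sqrt T)\le k/(\delta\sqrt T)$. Suppose that neither event occurs and that the walks have not met. They can remain apart until $2T$ only in two ways. Either the left walk makes fewer than $DT$ steps, which has probability at most $1/8$ by claim 3. Or a simple random walk started at most $\delta\sqrt T$ from $0$ avoids $0$ for $DT$ steps, which has probability at most $1/8$ for a small fixed $\delta$. Thus
$$
\rho(2T)\le\tfrac14\rho(T)+Ck/\sqrt T .
$$
Iterating from the first scale above $\cT$ gives $\rho(T)\le C(k/\sqrt T+\cT^2/T^2)$. By claim 2,
$$
J(2T)-J(T)\le CT\rho(T)+C\le C\big(k\sqrt T+\cT^2/T\big).
$$
Summing over scales proves \eqref{eq:rhoJ}.

Let $0\le T\le r\le T'\le t$. By \eqref{eq:p}, $|p(r)|^2\le\max_jp_j(r)\le\rho(T)/k$. Moreover, $p_j(r)$ is $\rho(T)/k$ times the difference of the probabilities of $V(r)\ge j$ and $U(r)\ge j$, both conditioned on $U(T)<V(T)$. Under this conditioning $U$ and $V$ remain martingales after $T$, and their mean square increments on $[T,T']$ are at most $J(T')/\rho(T)$. By Proposition \ref{prop:mart}, $p$ is $\beta$-regular on $[T,T']$ with
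\begin{equation}\label{eq:betagen}
\beta=\rho(T)/k+C\rho(T)^{3/2}J(T')^{1/2}/k^2 .
\end{equation}
For a scale $T$ and $T'=4T\wedge t$, this is at most $C(\zeta/k+\zeta^2\sqrt T/k^2)\le C\zeta^2\sqrt T/k^2$, which is \eqref{eq:beta}.

For a scale $T<2\cT$, use \eqref{eq:betagen} on $[0,2T\wedge t]$. It gives
$$
\beta\le1/k+C\sqrt\cT/k^2\le T^{-1/2}+C\sqrt\cT/k^2 ,
$$
so \eqref{eq:Np} follows from \eqref{eq:reg}. Each further interval $[T,2T]$ with $T\ge\cT$ adds at most $C(T^{2H-1/2}+\cT^2T^{2H-3/2}/k^2)$. Since $2H<3/2$, summation gives \eqref{eq:Np} for all scales.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

\subsection{The tagged particle}

Part 1 of Theorem \ref{thm:tag} is contained in the following statement, because $b$ is bounded when $H<1/4$.

\begin{proposition}\label{prop:moments}
If $H<3/4$, then $M_q(t)\le C_q\,b(t)$ for all $q\ge1$ and $t\ge1$. Consequently, $\|\cT(t,k,\eta)\|_q\le C\,b(t)^{2+\epsilon}$ for all fixed $q$, $\eta$ and $\epsilon>0$.
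\end{proposition}

\begin{proof}
Take $q\ge4$ so large that $\kappa(q+1)\le q-3$ and $\kappa q<q-2$, and put $n=q+1$. Apply Proposition \ref{prop:gauss} to $\bar Y_k(t)$ with $\Phi(x)=(|x|-k)_+^n$. By \eqref{eq:order}, \eqref{eq:Np} and the inequality $(x-k)_+\le x^2/k$,
\begin{align*}
\PP(|Y_0(t)|>3k)&\le k^{-n}\,\E\big(C|\xi|b(t)-k+C|\xi|\cT^\kappa/k\big)_+^n\\
&\le Ck^{-2n}\big(b(t)^{2n}+\E\cT^{\kappa n}\big).
\end{align*}
This holds for every $k\ge1$, and \eqref{eq:Tmom} is uniform in $k$. Since $2n>2q$, we get
$$
\|Y_0(t)\|_{2q}\le Cb(t)+CM_{2q}(t)^{\kappa q/(q-2)} .
$$
The right side is nondecreasing in $t$, so it also bounds $M_{2q}(t)$ after $C$ is increased. The exponent is less than $1$ and $M_{2q}(t)$ is finite. Hence $M_{2q}(t)\le Cb(t)$. The bound on $\cT$ follows from \eqref{eq:Tmom} with large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tag}, part 2]
Here $b=b(t)\to\infty$. Take $k=\lceil b^\kappa\rceil$. The difference $\bar Y_k(t)-Y_0(t)$ is $o(b)$ in $L^1$ by \eqref{eq:order} and $O(b)$ in $L^4$, so it is $o(b)$ in $L^2$.

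The variable $\hat Y_0(t)$ is the Wiener integral whose kernel $\hat p(r)$ is the law at time $r$ of a walk from $0$ that jumps to each neighbor at rate $D$. By Parseval's identity,
$$
\E\hat Y_0(t)^2=\frac{t^{2H}}{2\pi}\int_{-\pi}^\pi\psi\big(2Dt(1-\cos\theta)\big)\,d\theta,\qquad\psi(x)=\E\Big(\int_0^1e^{-xr}dW_0(r)\Big)^2 .
$$
Since $\psi(x)\sim H\Gamma(2H)x^{-2H}$ as $x\to\infty$, this has the asymptotics stated in the theorem. In particular, it is of order $b^2$. By Proposition \ref{prop:gauss}, it remains to show that
\begin{equation}\label{eq:goal}
\E\,\cN(p-\hat p;[0,t])=o(b^2).
\end{equation}
For $r\ge1$ we have $|\hat p(r)|^2\le Cr^{-1/2}$ and $|\partial_r\hat p(r)|^2\le Cr^{-5/2}$. So $\hat p$ is $CT^{-1/2}$-regular on $[T,4T]$, and $\cN(\hat p;[0,T])\le Cb(T)^2$.

\smallskip

\emph{Small scales.} Note that $(2-\kappa)(2\kappa-1)<1$, because $\kappa<1$. Fix $\lambda>2(2-\kappa)$ with $\lambda(\kappa-1/2)<1$. Since $b=t^{\kappa-1/2+o(1)}$, we have $b^\lambda=o(t)$. Let $T_*$ be the smallest scale above $b^\lambda$. Then $b(T_*)=o(b)$, also when $H=1/4$. By \eqref{eq:Np} and Proposition \ref{prop:moments}, with $\epsilon$ small,
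$$
\E\,\cN(p-\hat p;[0,T_*])\le Cb(T_*)^2+Cb^{2\kappa+\epsilon}=o(b^2).
$$

\emph{Large scales.} Uniformly over $T\ge T_*$, and for all $q$ and $\eta$, the choice of $\lambda$ gives
\begin{equation}\label{eq:sep}
k/\sqrt T\to0,\qquad\|\cT(t,k,\eta)\|_q/(k\sqrt T)\to0 .
\end{equation}
We prove below that
\begin{equation}\label{eq:llt}
\sup_{T_*\le r\le t}\sqrt r\ \E|p(r)-\hat p(r)|^2\to0 .
\end{equation}
Use \eqref{eq:beta} for the increments with $h\le\delta T$, and \eqref{eq:llt} for everything else. For scales $T_*\le T\le t/2$ this gives
$$
\E\,\cN(p-\hat p;[T,2T])\le\big(C\delta^{2H}+o(1)\big)T^{2H-1/2},
$$
uniformly in $T$. Summing over scales and letting $\delta\to0$ yields \eqref{eq:goal}.

\smallskip

\emph{Proof of \eqref{eq:llt}.} Take any sequence $t\to\infty$, with scales $T\in[T_*,t/2]$ and $r\in[T,2T]$ such that $r/T\to x$. By \eqref{eq:beta} and \eqref{eq:sep}, the variables $\sqrt T|p(r)-\hat p(r)|^2$ are uniformly integrable. So it suffices to show that they tend to $0$ almost surely along a subsequence. Choose it so that, almost surely, $\cT(t,k,\eta)/(k\sqrt T)\to0$ for $\eta=\eta_0$ and all rational $\eta\in(0,1)$. Fix such a realization of $W$.

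By \eqref{eq:p} and \eqref{eq:rhoJ}, the probability densities $y\mapsto\sqrt T\,p_{\lceil y\sqrt T\rceil}(r)$ have total variation at most $2\sqrt T\rho(T)/k=O(1)$. If they converge weakly to the centered Gaussian density of variance $2Dx$, then by Helly's theorem they converge to it in $L^1$, and hence in $L^2$. The rescaled $\hat p(r)$ has the same limit in $L^2$. So only weak convergence has to be checked.

Let $\phi$ be smooth with compact support, and let $\delta=2^{-l}<1$. Let $\phi_\delta$ be the convolution of $\phi$ with the centered Gaussian law of variance $2D(x-\delta)$. Consider the contact walk from $(i,t-\delta T)$ run down to time $t-r$. Let $S$ be its final position, and put $\Psi(i)=T^{-1/2}\,\bE\sum_{j\le S}\phi(j/\sqrt T)$. This function is bounded, and the Markov property gives
\begin{equation}\label{eq:test}
\sum_jp_j(r)\phi(j/\sqrt T)=\frac{\sqrt T}k\,\bE\big[\Psi(V(\delta T))-\Psi(U(\delta T))\big].
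\end{equation}
Suppose that $d(i)\le(\delta T)^2$. Apply claim 3 of Proposition \ref{prop:good} successively on the scales $\delta T,2\delta T,\dots,T$, with arbitrarily small $\eta$. The condition on $d$ is preserved from one scale to the next, since the walk makes $O(T)$ steps. The total number of steps is thus $2D(x-\delta)T+o(T)$ in $\bP$-probability. By Donsker's theorem, uniformly in such $i$,
$$
\Psi(i)=T^{-1/2}\sum_{j\le i}\phi_\delta(j/\sqrt T)+o(1).
$$
The error enters \eqref{eq:test} only when $U(\delta T)<V(\delta T)$, and $\sqrt T\rho(\delta T)/k=O(1)$. The sites with $d(i)>(\delta T)^2$ are negligible by \eqref{eq:range}. Therefore \eqref{eq:test} equals $\sum_jp_j(\delta T)\phi_\delta(j/\sqrt T)+o(1)$. Finally,
$$
\sum_j|j|\,p_j(\delta T)\le\frac{\bE[U(\delta T)^2+V(\delta T)^2]}k=\frac{k^2+J(\delta T)}k\le\big(C\sqrt\delta+o(1)\big)\sqrt T .
$$
So \eqref{eq:test} equals $\phi_\delta(0)+O(\sqrt\delta)+o(1)$. Letting $\delta\to0$ proves the weak convergence.
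\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tag}, part 3]
By Proposition \ref{prop:pressure}, the bounds \eqref{eq:crudeL} and \eqref{eq:crudeY} hold with $\gamma=4H/3$ if $H>3/4$, and with any $\gamma\in(1,4]$ if $H=3/4$. The upper bounds follow from \eqref{eq:crudeY}. For the lower bounds, \eqref{eq:block} and \eqref{eq:crudeL} give
$$
\|Y_0(t)\|_2\ge\|\bar Y_k(t)\|_2\ge t^Hk^{-1/2}-Ct^{H+\gamma/4}k^{-1}.
$$
Take $k$ to be a large multiple of $t^{\gamma/2}$. Then $\|Y_0(t)\|_2\ge ct^{H-\gamma/4}$, as required.
\end{proof}

\subsection{The gaps}

Suppose that $t_n\to\infty$ and that $Z(t_n)$ converges in law to $Z$. The sequence $Z$ is stationary, and $\E Z_0\le1$. By the ergodic theorem, its averages to the right and to the left of $0$ converge to one random variable $z$ with $\E z\le1$.

\begin{proof}[Proof of Theorem \ref{thm:gap}, part 1]
Fix $T>0$ and put $v=(1+T/t)^{-H}$. By \eqref{eq:scale}, $m(t+T)=v^{-1}\E L_0^v(t)$. The convex functions $v\mapsto\E L_0^v(t)/t$ converge to the smooth function $\Pi$, so their slopes converge locally uniformly. Since $1-v\sim HT/t$, it follows that
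$$
m(t+T)-m(t)\to HT\big(\Pi(1)+D\big)=\Pi(1)T .
$$
Along a subsequence, the triples $\big(Z(t_n),\,W(t_n+\cdot)-W(t_n),\,L_0(t_n+T)-L_0(t_n)\big)$ therefore converge in law to some $(Z,\tilde W,\Lambda_T)$, with $\Lambda_T\ge0$ and $\E\Lambda_T\le\Pi(1)T$. The inequalities \eqref{eq:restart} for strategies with bounded $N$ define a closed set of triples. So almost surely
$$
\Lambda_T\ge G(\tilde W)-\sum_jg_jZ_j
$$
for all such strategies from $(0,T)$. By truncation, this holds for all strategies.

Now fix $v>0$ and use the contact walk of $\tilde L^v$. It has $G(\tilde W)=\tilde L^v_0(T)+v\nu$. As $T\to\infty$, we have $\tilde L_0^v(T)/T\to\Pi(v)$ and $\nu/T\to-\Pi'(v)$ in probability, by Proposition \ref{prop:clock}, its proof and scaling. Define $y_0=0$ and $y_{j+1}-y_j=Z_j-z$. For each $\epsilon>0$ there is a finite random $K$ with $|y_j|\le\epsilon|j|+K$. The first inequality in \eqref{eq:grad} gives $|\sum_jg_jZ_j-z\nu|\le2\epsilon\nu+K\sqrt{2\nu}$. Thus
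$$
\Lambda_T/T\ge\Pi(v)+\Pi'(v)(z-v)-o(1)\quad\text{in probability}.
$$
Take the maximum over finitely many $v$, let $T\to\infty$, and then let the set of $v$ become dense. We obtain $\E\Pi(z)\le\Pi(1)$, where $\Pi(0)=\infty$. But $\Pi$ is strictly convex and strictly decreasing, and $\E z\le1$. Hence $z=1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}, part 2]
Suppose that $\PP(Z_0(t_n)\ge\delta)\ge2\theta>0$ for some $\delta>0$ and all $n$, where $Z(t_n)\to Z$ in law. By Proposition \ref{prop:map}, $\E|Z_0^v(t)-Z_0(t)|=|v-1|$. Together with \eqref{eq:scale}, this shows that $Z(t_n+T)\to Z$ in law for every fixed $T$.

Put $v=\theta\delta/2$. Call a site \emph{loose} if the average of $Z(t_n)$ over every interval containing it is at least $v$. Consider the sites of $[1,l]$ that lie in an interval of length at most $K$ with average below $v$. They can be covered by such intervals with multiplicity at most two, so their gaps sum to at most $2v(l+2K)$. Taking expectations and letting $l\to\infty$ and then $K\to\infty$, we get $\E[Z_0(t_n);0\text{ is not loose}]\le2v$. Hence each site is loose with probability at least $\theta$. Let $\ell_i=L_i(t_n+T)-L_i(t_n)$. By \eqref{eq:avg} and the equality case of \eqref{eq:restart},
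\begin{equation}\label{eq:loose}
0\le\ell_i\le\tilde L_i^v(T)\quad\text{at loose sites } i,\qquad\text{and}\qquad\E\tilde L_i^v(T)\le CT^{4H/3}\quad(T\ge1).
\end{equation}

Let $\lambda$ and $T$ be large and set $k=\lceil\lambda T^{2H/3}\rceil$. By Jensen's inequality, four independent uniform sites of $[1,k]$ are all loose with probability at least $\theta^4$. So there are deterministic sites $j_1<\dots<j_4$ in $[1,k]$, at mutual distances at least $ck$, that are all loose with probability at least $\theta^4/2$. Here $c$ depends only on $\theta$. Choose $a_1,\dots,a_4$ with $\sum|a_l|=1$ such that $\sum a_lQ(j_l)=0$ for all polynomials $Q$ of degree at most two. The variable
$$
\Xi=\sum_{l=1}^4a_l\sum_{j=1}^{j_l}\tilde W_j(T)
$$
is centered Gaussian. One of the sums $a_l+\dots+a_4$, $l\ge2$, has modulus at least $1/8$. So the variance of $\Xi$ is at least $ckT^{2H}\ge c\lambda T^{8H/3}$.

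For a sequence of gaps $Z'$, put $\varepsilon_k(Z')=\inf_{\alpha}\max_{j\le k}|Z'_0+\dots+Z'_{j-1}-\alpha j|$. This function is continuous, and $\varepsilon_k(Z)/k\to0$ almost surely. At any time $s$, the sums $\sum_{j=1}^iX_j(s)$, $i\le k$, are within $k\varepsilon_k(Z(s))$ of a quadratic polynomial in $i$. On the other hand, \eqref{eq:sys} gives
$$
\sum_{j=1}^i\tilde W_j(T)=\sum_{j=1}^i\big(X_j(t_n+T)-X_j(t_n)\big)+\ell_i-\ell_0 .
$$
Consequently,
$$
|\Xi|\le\max_l\ell_{j_l}+k\,\varepsilon_k(Z(t_n))+k\,\varepsilon_k(Z(t_n+T)).
$$
Let $n\to\infty$ and then $T\to\infty$. The last two terms are $o(T^{4H/3})$ in probability. By \eqref{eq:loose} and Markov's inequality,
$$
\theta^4/2\le\PP\big(|\Xi|\le2\lambda^{1/4}T^{4H/3}\big)+C\lambda^{-1/4}+o(1)\le C\lambda^{-1/4}+o(1),
$$
with $C$ independent of $\lambda$. This is a contradiction for large $\lambda$.
\end{proof}

\begin{rmk}
Proposition \ref{prop:map} is deterministic, so it applies to any admissible noise. Gaussianity is used mainly in Proposition \ref{prop:gauss}. Self-similarity serves to compare different densities, and in particular it makes the pressure differentiable.
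\end{rmk}

\begin{thebibliography}{GOS}

\bibitem[AS]{AS} S.~Armstrong, C.~Smart, Quantitative stochastic homogenization of convex integral functionals, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 423--481.

\bibitem[A]{A} R.~Arratia, The motion of a tagged particle in the simple symmetric exclusion system on $\zz$, Ann. Probab. 11 (1983), 362--373.

\bibitem[BS]{BS} E.~Barkai, R.~Silbey, Diffusion of tagged particle in an exclusion process, Phys. Rev. E 81 (2010), 041129.

\bibitem[BE]{BE} N.~G.~de Bruijn, P.~Erd\H{o}s, Some linear and some quadratic recursion formulas II, Indag. Math. 14 (1952), 152--163.

\bibitem[CPY]{CPY} G.~Carnevale, Y.~Pomeau, W.~Young, Statistics of ballistic agglomeration, Phys. Rev. Lett. 64 (1990), 2913--2916.

\bibitem[DZ]{DZ} J.-D.~Deuschel, L.~Zambotti, Bismut--Elworthy's formula and random walk representation for SDEs with reflection, Stochastic Process. Appl. 115 (2005), 907--925.

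\bibitem[Do]{Do} P.~Dolai, A.~Das, A.~Kundu, C.~Dasgupta, A.~Dhar, K.~V.~Kumar, Universal scaling in active single-file dynamics, Soft Matter 16 (2020), 7077--7087.

\bibitem[DGL]{DGL} D.~D\"urr, S.~Goldstein, J.~Lebowitz, Asymptotics of particle trajectories in infinite one-dimensional systems with collisions, Comm. Pure Appl. Math. 38 (1985), 573--597.

\bibitem[GCB]{GCB} L.~Galliano, M.~Cates, L.~Berthier, Two-dimensional crystals far from equilibrium, Phys. Rev. Lett. 131 (2023), 047101.

\bibitem[GOS]{GOS} G.~Giacomin, S.~Olla, H.~Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, Ann. Probab. 29 (2001), 1138--1172.

\bibitem[GS]{GS} V.~Gorin, M.~Shkolnikov, Limits of multilevel TASEP and similar processes, Ann. Inst. Henri Poincar\'e Probab. Stat. 51 (2015), 18--27.

\bibitem[H]{H} T.~E.~Harris, Diffusion with ``collisions'' between particles, J. Appl. Probab. 2 (1965), 323--338.

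\bibitem[HR]{HR} J.~M.~Harrison, M.~Reiman, Reflected Brownian motion on an orthant, Ann. Probab. 9 (1981), 302--308.

\bibitem[I]{I} H.~Ikeda, Harmonic chain far from equilibrium: single-file diffusion, long-range order, and hyperuniformity, SciPost Phys. 17 (2024), 103.

\bibitem[KW]{KW} O.~Kella, W.~Whitt, Stability and structural properties of stochastic storage networks, J. Appl. Probab. 33 (1996), 1169--1180.

\bibitem[LP]{LP} L.~Levine, Y.~Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, Potential Anal. 30 (2009), 1--27.

\bibitem[Li]{Li} L.~Lizana, T.~Ambj\"ornsson, A.~Taloni, E.~Barkai, M.~Lomholt, Foundation of fractional Langevin equation: harmonization of a many-body problem, Phys. Rev. E 81 (2010), 051118.

\bibitem[NS]{NS} A.~Naddaf, T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997), 55--84.

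\bibitem[PS]{PS} M.~Peligrad, S.~Sethuraman, On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion, ALEA 4 (2008), 245--255.

\bibitem[Pe]{Pe} J.~K.~Percus, Anomalous self-diffusion for one-dimensional hard cores, Phys. Rev. A 9 (1974), 557--559.

\bibitem[PT]{PT} V.~Pipiras, M.~Taqqu, Integration questions related to fractional Brownian motion, Probab. Theory Related Fields 118 (2000), 251--291.

\bibitem[Pi]{Pi} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\end{thebibliography}

\end{document}
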